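\documentclass[12pt,a4paper,fleqn]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb,latexsym}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\e}{\varepsilon}
\newcommand{\str}{\mathrm{str}}
\newcommand{\sot}{\,\widetilde{\otimes}\,}
\newcommand{\proof}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{Negative Moments and the Singularities of Laws\\ on Wiener Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

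\begin{abstract}
We prove that the density of any non-constant random variable in a finite sum of Wiener chaoses is infinitely differentiable outside a finite set. The number of points at which it fails to be $C^k$ is bounded in terms of $k$ and the degree alone. The proof combines integration by parts by means of the divergence operator with an algebraic criterion for the Malliavin determinant to have negative moments of all orders. The criterion implies that every Wiener polynomial is an ordinary polynomial in finitely many multiple integrals forming a non-degenerate vector. As an illustration, we check it for Hermite processes of arbitrary order.
\end{abstract}
\textbf{Keywords:} Wiener chaos; smoothness of densities; negative moments; Malliavin calculus; strength of a polynomial; Hermite process.

\section{Introduction}

Once a random variable is known to have a density, one would like to know where this density is smooth. For a polynomial in finitely many independent Gaussian variables, algebraic geometry gives the answer: singularities can occur only at critical values of the polynomial, and there are finitely many of those. This paper is about the same question for polynomials in {\it infinitely} many Gaussian variables, that is, for finite sums of multiple Wiener--It\^o integrals.

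Let $X$ be an isonormal Gaussian process over a Hilbert space $\HH$. We write $\PP_d$ for the sum of its Wiener chaoses of orders $0,\ldots,d$, and $\PP=\bigcup_d\PP_d$ (definitions are recalled in Section 2). By a theorem of Shigekawa \cite{Shi}, every non-constant $F\in\PP$ has a density $p_F$. When $d\leq2$, one diagonalizes $F$ and finds that $p_F$ has at most one singular point. When $d\geq3$ there is no diagonalization, and the finite-dimensional argument also breaks down, because Sard's theorem is false in infinite dimension \cite{Kupka,Bonic}. For instance, the critical values of the cubic polynomial
\begin{equation}\label{kupka}
x\mapsto\sum_{k\geq1}2^{-k}\big(3k^2x_k^2-2k^3x_k^3\big),\quad x\in\ell^2,
\end{equation}
fill the interval $[0,1]$.

Describing the regularity of $p_F$ for $d\geq3$ has remained an open problem; see \cite{Bog} for a survey. The best general result is global and of low order. Bogachev, Kosov and Zelenov \cite{BKZ} proved that $p_F$ lies in the Nikol'skii--Besov class $B^{1/d}_{1,\infty}$, and functions in this class may be unbounded on every interval.

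The usual way to obtain more goes through the Malliavin matrix $\Gamma_G=(\langle DG_k,DG_l\rangle)_{k,l}$ of a vector $G=(G_1,\ldots,G_m)$. One calls $G$ {\it non-degenerate} if
\begin{equation}\label{nondeg}
E[(\det\Gamma_G)^{-p}]<\infty\quad\mbox{for all }p>0.
\end{equation}
Our starting point is the method of Nourdin and Nualart \cite{NN}, which has two parts. First, the score of $F$ is represented through the divergence operator as
\begin{equation}\label{score}
\frac{p_F'}{p_F}(F)=-E\big[\delta(DF\|DF\|^{-2})\,\big|\,F\big],
\end{equation}
so that regularity is reduced to negative moments of $\|DF\|$. Second, these moments are obtained by splitting $\|DF\|^2$ into many blocks, each of which contributes a small power through the Carbery--Wright inequality \cite{CW}. In \cite{NN} the blocks come from the special form of the quadratic variation of fractional Brownian motion. We shall see that blocks exist in complete generality, unless the leading kernel of $F$ is a finite sum of products, and that this obstruction can be removed by lowering the degree.

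Our main result is the following.

\begin{thm}\label{main}
Let $d\geq1$ and let $F\in\PP_d$ be non-constant.
\begin{enumerate}
\item[(i)] There is a finite set $\Sigma\subset\R$ such that $p_F$ is $C^\infty$ on $\R\setminus\Sigma$. Moreover, $p_F$ and all its derivatives decay faster than any power at infinity.
\item[(ii)] For each $k\geq0$, the density $p_F$ is $C^k$ outside a set of at most $n(d,k)$ points, where $n(d,k)$ depends neither on $F$ nor on $\HH$.
\end{enumerate}
\end{thm}

Part (ii) has content even when $\HH=\R^n$, since a polynomial of degree $d$ in $n$ variables may have $(d-1)^n$ critical values. Our bound $n(d,k)$ is enormous, and we do not know its true size.

Theorem \ref{main} rests on a criterion for (\ref{nondeg}). The {\it strength} $\str(f)$ of a kernel $f\in\HH^{\odot q}$, $q\geq1$, is the least integer $n\geq0$ such that
\[
f=\sum_{i=1}^na_i\sot b_i,\qquad a_i\in\HH^{\odot r_i},\quad b_i\in\HH^{\odot(q-r_i)},\quad1\leq r_i\leq q-1,
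\]
and is $+\infty$ if there is no such representation. Thus a nonzero kernel of order one has infinite strength, and a kernel of order two has finite strength if and only if it has finite rank. For a family $\ff=(f_1,\ldots,f_m)$ with $f_l\in\HH^{\odot q_l}$ and $q_l\geq1$, let $\str(\ff)$ be the smallest strength of a non-trivial linear combination of members of $\ff$ having the same order. We say that $G=(G_1,\ldots,G_m)$ {\it has leading kernels} $\ff$ if $G_l-I_{q_l}(f_l)\in\PP_{q_l-1}$ for all $l$.

\begin{thm}\label{criterion}
For a finite family of kernels $\ff$, the following two assertions are equivalent:
\begin{enumerate}
\item[(a)] $\str(\ff)=+\infty$;
\item[(b)] every vector $G$ with leading kernels $\ff$ is non-degenerate.
\end{enumerate}
When they hold, every such $G$ has a density in the Schwartz space $\mathcal S(\R^m)$.
\end{thm}

The criterion leads to a structure theorem, which brings questions about laws on $\PP$ back to finite dimension.

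\begin{thm}\label{structure}
Let $F_1,\ldots,F_r\in\PP_d$ be not all constant. There exist a non-degenerate vector of multiple integrals $G=(I_{q_1}(f_1),\ldots,I_{q_m}(f_m))$, with $1\leq q_l\leq d$, and real polynomials $Q_1,\ldots,Q_r$ of degree at most $d$, such that $F_i=Q_i(G)$ almost surely for all $i$. The density of $G$ belongs to $\mathcal S(\R^m)$.
\end{thm}

Here are two consequences. The first one is the multidimensional version of Theorem \ref{main}(i).

\begin{cor}\label{vector}
Let $F\in\PP^r$. There exist a nonzero polynomial $h$ on $\R^r$ and a random variable $Z$ with moments of all orders such that
\begin{equation}\label{sard}
h(F)^2\leq Z\det\Gamma_F\quad\mbox{almost surely.}
\end{equation}
Either $h(F)=0$ almost surely, or $F$ has a density which is $C^\infty$ on $\{h\neq0\}$.
\end{cor}

The second one applies in particular to $Y=F-a$ and to $Y=\|DF\|^2$, for $F\in\PP$ non-constant.

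\begin{cor}\label{zeta}
Let $Y\in\PP$ be nonzero. The function $z\mapsto E[|Y|^z]$, ${\rm Re}\,z>0$, extends meromorphically to $\C$, and its poles are negative rational numbers. The exponent $p^*=\sup\{p\geq0:E[|Y|^{-p}]<\infty\}$ is either infinite or a positive rational number. In the latter case, $E[|Y|^{-p^*}]=\infty$.
\end{cor}

Let us compare these statements with earlier work. Negative moments of the Malliavin derivative were characterized on the second chaos by Hu, Lu and Nualart \cite{HLN}, and were established for particular sequences in \cite{NN,HNTX}. Herry, Malicet and Poly \cite{HMP} then proved that, on a fixed chaos, a negative moment of any given order is finite as soon as the law is close enough to a Gaussian one. Their theorem underlies recent local limit theorems such as \cite{CCL}. Our results assume no proximity to the Gaussian law. On the other hand, our constants depend on $F$, so we do not recover the uniform estimates of those papers. The dichotomy between an algebraic relation and absolute continuity in Corollary \ref{vector} is due to Kusuoka \cite{Kus} (see also \cite{NNP}). What we add is (\ref{sard}) and the smoothness of the density.

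The closest relative of Theorem \ref{structure} is a theorem of Kane \cite{Kane}; see also De and Servedio \cite{DS}. Kane approximates a Gaussian polynomial by a polynomial in boundedly many others, which are jointly anticoncentrated at one prescribed scale. Because of the approximation error and of the fixed scale, this does not give pointwise information on the density. Our representation is exact and holds at all scales at once.

Several tools are borrowed from algebra and number theory. Strength is Schmidt's $h$-invariant \cite{Sch}, under the name given to it by Ananyan and Hochster \cite{AH}. The degree-lowering procedure of Section 4.1 is the standard one \cite{Sch,GT,AH}, and Erman, Sam and Snowden \cite{ESS} used strength to show that certain rings of series in infinitely many variables are polynomial rings. In finite dimension, forms of high strength are known to have large diagonal restrictions \cite{KZ,BDDE}. We need such a statement over $\R$ and with square-summable factors, and we prove it in Section 3.2. There, the block-by-block construction goes back to Brauer \cite{Bra}, and the idea of differentiating a rational identity comes from Cohen and Moshkovitz \cite{CM}. The differencing in Section 3.3 is Weyl's, in the probabilistic form used in \cite{Got,CTV}.

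The criterion is easy to check in practice. For example, the proof will show that $\sum_k\mu_ke_k^{\otimes q}$ has infinite strength when $(e_k)$ is orthonormal and infinitely many $\mu_k$ are nonzero. Hence (\ref{kupka}), evaluated at independent standard Gaussian variables, has a Schwartz density. For a less artificial example, take $\HH=L^2(\R)$, $q\geq1$ and $H\in(\frac12,1)$. The {\it Hermite process} of order $q$ and index $H$ is $Z_t=I_q(f_t)$, where
\begin{equation}\label{hermite}
f_t(y_1,\ldots,y_q)=c_{H,q}\int_0^t\prod_{a=1}^q(s-y_a)_+^{-\alpha}\,ds,\qquad\alpha=\frac12+\frac{1-H}q,
\end{equation}
and $c_{H,q}>0$ is a normalizing constant. Loosveldt, Nachit, Nourdin and Tudor proved that its finite-dimensional laws are absolutely continuous \cite{LNNT1}, and that they have Schwartz densities when $q=2$ \cite{LNNT2}. Our method handles all orders in a few lines.

\begin{thm}\label{herm}
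For all $q\geq1$, $H\in(\frac12,1)$ and $0<t_1<\cdots<t_m$, the vector $(Z_{t_1},\ldots,Z_{t_m})$ is non-degenerate and has a density in $\mathcal S(\R^m)$.
\end{thm}

The paper is organized as follows. Section 2 fixes the notation, gives a local version of (\ref{score}) and lists the algebraic facts we use. Theorem \ref{criterion} is proved in Section 3. Theorems \ref{main} and \ref{structure} and the two corollaries are proved in Section 4, and Theorem \ref{herm} in Section 5.

\section{Notation and preliminaries}

\subsection{Gaussian analysis and Malliavin calculus}

We refer to \cite{Nua} for the facts in this subsection. Let $\HH$ be a real separable Hilbert space, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, and let $X=\{X(h):h\in\HH\}$ be an isonormal process. We denote by $\HH^{\otimes q}$ and $\HH^{\odot q}$ the Hilbert tensor power and its symmetric part, and by $\sot$ the symmetrized tensor product. A tensor $f\in\HH^{\otimes q}$ is identified with the continuous multilinear form
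\[
f(v_1,\ldots,v_q)=\langle f,v_1\otimes\cdots\otimes v_q\rangle .
\]
Filling some of its slots with fixed vectors gives again a Hilbert tensor, of lower order.

The $q$th chaos is $\{I_q(f):f\in\HH^{\odot q}\}$, where $I_q$ is the multiple integral. The space $\PP$ is an algebra, and its elements have moments of all orders. The product formula implies
\begin{equation}\label{product}
I_r(a)I_s(b)-I_{r+s}(a\sot b)\in\PP_{r+s-2}\qquad(r,s\geq1).
\end{equation}

Let $D$ be the Malliavin derivative and $\delta$ its adjoint. If $F,R\in\PP$, then $\langle DF,DR\rangle$ and $\delta(R\,DF)$ belong to $\PP$. For smooth $G$ and $u$, one has
\begin{equation}\label{ipp}
E[\langle DG,u\rangle]=E[G\delta(u)],\qquad\delta(Gu)=G\delta(u)-\langle DG,u\rangle.
\end{equation}

Let $V\subset\HH$ have an orthonormal basis $e_1,\ldots,e_n$, and set $x=\sum_kX(e_k)e_k$. Expanding in Hermite polynomials shows that any $F\in\PP_q$ with leading kernel $f$ can be written as
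\begin{equation}\label{section}
F=f(x,\ldots,x)+P_\omega(x).
\end{equation}
Here $P_\omega$ is a polynomial on $V$ of degree at most $q-1$, whose random coefficients depend only on the restriction of $X$ to $V^\perp$. For $h\in V$, $\langle DF,h\rangle$ is the derivative of the right-hand side with respect to $x$ in the direction $h$.

For $G\in\PP^m$, we set
\[
\lambda_G=\min_{|\theta|=1}\Big\|\sum_l\theta_lDG_l\Big\|,\qquad\Lambda_G=\Big(\sum_l\|DG_l\|^2\Big)^{1/2}.
\]
We have $\lambda_G^{2m}\leq\det\Gamma_G\leq\lambda_G^2\Lambda_G^{2m-2}$, and $\Lambda_G$ has moments of all orders. So $G$ is non-degenerate if and only if $E[\lambda_G^{-p}]<\infty$ for all $p>0$.

\subsection{Local integration by parts}

The next lemma is the classical argument behind (\ref{score}), localized and iterated. We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives.

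\begin{lemma}\label{local}
Let $F\in\PP^r$ have law $\mu$, let $\Delta=\det\Gamma_F$, and let $\psi\in C_b^\infty(\R^r)$ have support $A$. Let $k\geq0$ and $K=k+r+1$. If
\begin{equation}\label{locneg}
E[\mathbf 1_{\{F\in A\}}\Delta^{-2K-1}]<\infty,
\end{equation}
then the measure $\psi\mu$ has a $C^k$ density. If (\ref{locneg}) holds for all $K$, this density belongs to $\mathcal S(\R^r)$.
\end{lemma}

\proof Let $u_i=\sum_j{\rm adj}(\Gamma_F)_{ij}DF_j$, so that $\langle DF_j,u_i\rangle=\Delta\mathbf 1_{\{i=j\}}$. Take $\phi,\chi\in C_b^\infty$ with $\chi$ supported in $A$, take $R\in\PP$ and an integer $0\leq b\leq2K-2$. Apply (\ref{ipp}) to $\phi(F)$ and to the field $\chi(F)R(\Delta+\eta)^{-b-1}u_i$, and let $\eta\downarrow0$. This gives
\[
E[\partial_i\phi(F)\,\chi(F)R\Delta^{-b}]=E[\phi(F)W],
\]
where
\[
W=\chi(F)\frac{R\delta(u_i)-\langle DR,u_i\rangle}{\Delta^{b+1}}-\partial_i\chi(F)\frac R{\Delta^b}+(b+1)\chi(F)\frac{R\langle D\Delta,u_i\rangle}{\Delta^{b+2}}.
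\]
The passage to the limit is justified by dominated convergence, using (\ref{locneg}) and H\"older's inequality. The variable $W$ is a sum of terms of the same form as $\chi(F)R\Delta^{-b}$, with $b$ increased by at most $2$. Starting from $b=0$, we may therefore iterate $K$ times. With $\phi(x)=e^{i\xi\cdot x}$, we get
\[
E[e^{i\xi\cdot F}\psi(F)R]=O(|\xi|^{-K})\quad\mbox{as $|\xi|\to\infty$, for every }R\in\PP.
\]
The choice $R=1$ and Fourier inversion give the first claim. Taking for $R$ the monomials in $F$ gives the second.\fin

\subsection{Four facts from algebraic geometry}

\begin{enumerate}
\item[(A1)] {\it Algebraic Sard theorem} \cite[\S3A]{Mum}. If $Q:\C^m\to\C^r$ is polynomial, the image of the set where its Jacobian matrix has rank less than $r$ is contained in the zero set of a nonzero polynomial.
\item[(A2)] {\it Nullstellensatz.} If a polynomial vanishes at the common complex zeros of $M_1,\ldots,M_n$, one of its powers lies in the ideal they generate.
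\item[(A3)] {\it B\'ezout inequality} \cite[Example 8.3.1]{Ful}. The common zero set in $\C^m$ of $m$ polynomials of degree at most $d$ has at most $d^m$ irreducible components.
\item[(A4)] {\it Bernstein--Kashiwara theorem} \cite{Ber,Kas}. For each nonzero polynomial $P$, there exist a nonzero polynomial $b(s)$, whose roots are negative rational numbers, and a differential operator $\mathcal D(s)$, with coefficients polynomial in $(s,x)$, such that $b(s)P^s=\mathcal D(s)P^{s+1}$.
\end{enumerate}

\section{Proof of Theorem \ref{criterion}}

\subsection{Preparation to the proof}

We first say what we mean by blocks. Consider kernels $f_1,\ldots,f_m$ of the same order $q$, and view $f=(f_1,\ldots,f_m)$ as an $\R^m$-valued multilinear form. A {\it diagonal system} of length $n$ for $f$ is a family of vectors $(h_{i,a})_{1\leq i\leq n,\,1\leq a\leq q}$ in $\HH$ such that
\[
f(h_{i_1,1},\ldots,h_{i_q,q})=0\quad\mbox{unless }i_1=\cdots=i_q.
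\]
Its $i$th {\it block} is $(h_{i,1},\ldots,h_{i,q})$, and the {\it weight} of this block is $t_i=f(h_{i,1},\ldots,h_{i,q})\in\R^m$. Deleting blocks from a diagonal system leaves a diagonal system.

Let now $\ff$ be a family of kernels of arbitrary orders, $m_q$ of which have order $q$. For $N\geq1$, consider the following property.
\begin{enumerate}
\item[$(B_N)$] For each $q$ with $m_q\geq1$, the kernels of order $q$ have a diagonal system of length $Nm_q$ whose weights can be split into $N$ bases of $\R^{m_q}$.
\end{enumerate}
We show in Section 3.2 that high strength implies $(B_N)$, and in Section 3.3 that $(B_N)$ gives negative moments.

\subsection{Constructing the blocks}

For $S\subset\{1,\ldots,q\}$, we write $v_S=(v_a)_{a\in S}$.

\begin{lemma}\label{null}
Let $f\in\HH^{\odot q}$. For $k=1,\ldots,s$, let $S_k$ be a nonempty proper subset of $\{1,\ldots,q\}$, and let $c_k\in\HH^{\otimes|S_k|}$. Assume that $f(v_1,\ldots,v_q)=0$ whenever
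\begin{equation}\label{constraints}
c_k(v_{S_k})=0\quad\mbox{for all }k=1,\ldots,s.
\end{equation}
Then $\str(f)\leq2^q(s+1)^{q+1}$.
\end{lemma}

\proof If $q=1$, there is no constraint and $f=0$. Assume $q\geq2$.

\medskip
{\it Step 1: solving (\ref{constraints}).} Let $s_j$ be the number of indices $k$ with $\max S_k=j$. For $j=1,\ldots,q$ in turn, we construct a set $W_j\subset\HH$ with at most $s_j$ elements, and functions $\varphi_{j,w}$, such that the vectors
\begin{equation}\label{param}
v_j=u_j+\sum_{w\in W_j}\varphi_{j,w}(u_1,\ldots,u_j)\,w
\end{equation}
satisfy (\ref{constraints}). The construction is valid for $u=(u_1,\ldots,u_q)$ in a nonempty open set $\Omega\subset\HH^q$, which may shrink at each stage.

Let $\ell_1,\ldots,\ell_n$ be the forms in $u$ obtained from $c_1,\ldots,c_s,f$ by filling some of the slots $a$ with elements of $W_a$. For the $c_k$ we allow that no slot is filled, whereas for $f$ at least one must be. Then $n\leq(s+1)^{q+1}$, and each $\ell_i$ is independent of at least one of $u_1,\ldots,u_q$. Call a function on $\Omega$ {\it admissible} if it is a quotient of two polynomials in $\ell_1(u),\ldots,\ell_n(u)$ whose denominator does not vanish on $\Omega$. The functions $\varphi_{j,w}$ will be admissible.

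Suppose that $v_1,\ldots,v_{j-1}$ have been constructed. For $u\in\Omega$, consider the linear map
\[
L_u:\HH\to\R^{s_j},\qquad L_uh=\big(c_k(v_{S_k\setminus\{j\}},h)\big)_{k:\,\max S_k=j}.
\]
It depends only on $u_1,\ldots,u_{j-1}$, and does so continuously. Let $\rho\leq s_j$ be its maximal rank on $\Omega$. Choose a set $W_j$ of $\rho$ vectors, and $\rho$ coordinates of $\R^{s_j}$, such that the corresponding minor of $L_u$ is nonzero at some point of $\Omega$. Shrink $\Omega$ to the open set where this minor is nonzero. (If $\rho=0$, take $W_j=\emptyset$.)

By maximality of $\rho$, the vectors $L_uw$, $w\in W_j$, form a basis of the range of $L_u$ for each $u\in\Omega$. Hence there is a unique choice of coefficients in (\ref{param}) for which $L_uv_j=0$. By multilinearity and the induction hypothesis, the coordinates of $L_uw$ and of $L_uu_j$ are admissible. By Cramer's rule, so are the coefficients $\varphi_{j,w}$.

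\medskip
{\it Step 2: differentiating.} By assumption, $f(v_1,\ldots,v_q)=0$ on $\Omega$. Insert (\ref{param}) and expand. One term is $f(u_1,\ldots,u_q)$, and all the others are admissible. Thus, near a fixed point $u^0\in\Omega$,
\[
f(u)=\Theta(\ell_1(u),\ldots,\ell_n(u)),
\]
with $\Theta$ a rational function that is regular at $(\ell_i(u^0))_i$.

Take $u_a=u_a^0+z_ah_a$ and apply $\partial_{z_1}\cdots\partial_{z_q}$ at $z=0$. The left-hand side gives $f(h_1,\ldots,h_q)$. By the chain rule, the right-hand side gives a linear combination, with coefficients independent of $h$, of products
\[
\prod_{B\in\pi}\ell_{i(B)}^B(h_B).
\]
Here $\pi$ runs over the partitions of $\{1,\ldots,q\}$, and $\ell_i^B(h_B)$ is the derivative of $\ell_i$ with respect to $(z_a)_{a\in B}$ at $z=0$. Each $\ell_i^B$ is either zero or obtained from $\ell_i$ by filling the slots outside $B$ with the vectors $u_a^0$. In particular it belongs to $\HH^{\otimes|B|}$.

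The partition with a single part contributes nothing, since each $\ell_i$ misses a variable. Group the remaining terms according to the part $B$ that contains $1$ and to the index $i(B)$. This writes $f$ as a sum of at most $2^qn$ terms of the form $a(h_B)\,b(h_{B^c})$, where $B$ is a nonempty proper subset and $a,b$ are Hilbert tensors. Symmetrizing gives the result.\fin

\begin{lemma}\label{blocks}
Let $\ff$ consist of $m$ kernels of orders at most $d$, and let $N\geq1$. If
\[
\str(\ff)>2^d\big(m(Nm)^d+1\big)^{d+1},
\]
then $(B_N)$ holds.
\end{lemma}

\proof Fix $q$, and let $f$ be the $\R^{m_q}$-valued form made of the kernels of order $q$. Suppose that a diagonal system of length $n<Nm_q$ has been constructed. A tuple $(v_1,\ldots,v_q)$ can be added to it as a new block if and only if $f$ vanishes whenever some slots $a$ are filled with $v_a$ and the others with old vectors $h_{i_a,a}$, both kinds being present. These are at most $m(n+1)^q\leq m(Nm)^d$ equations of the type (\ref{constraints}).

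The weights $f(v_1,\ldots,v_q)$ of their solutions span $\R^{m_q}$. Otherwise some combination $\theta\cdot f$ with $\theta\neq0$ would vanish on all solutions, and Lemma \ref{null} would contradict the assumption on $\str(\ff)$. We can thus choose the new block with its weight outside any prescribed proper subspace. Doing so repeatedly, we complete $N$ bases one after another.\fin

\subsection{From blocks to negative moments}

The important feature of the next estimate is that it is uniform in the lower order terms of $F$.

\begin{lemma}\label{smallball}
Let $(h_{i,a})_{i\leq N,\,a\leq q}$ be vectors of $\HH$. There is a constant $C$, depending only on these vectors, with the following property. Let $F\in\PP_q$ have leading kernel $f$, and suppose that $(h_{i,a})$ is a diagonal system for $f$ whose weights satisfy $|t_i|\geq\tau>0$. Then
\[
P(\|DF\|\leq\e)\leq C(\e/\tau)^{N/(q2^q)},\qquad\e>0.
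\]
\end{lemma}

\proof We may assume $\e\leq\tau$. If $q=1$, then $\|DF\|=\|f\|\geq\tau/\|h_{1,1}\|$ and the bound is clear. Let $q\geq2$, and use (\ref{section}) with $V$ the span of the $h_{i,a}$. For fixed $\omega$, the variable
\[
Y_i(x)=\langle DF,h_{i,q}\rangle
\]
is a polynomial of degree at most $q-1$ in $x\in V$, whose part of degree $q-1$ is $qf(x,\ldots,x,h_{i,q})$. The event $\{\|DF\|\leq\e\}$ is contained in
\[
\mathcal E=\{|Y_i(x)|\leq C_0\e\mbox{ for all }i\leq N\},\qquad C_0=\max_i\|h_{i,q}\|.
\]

Let $\sigma^{-2}=\sum_{i,a}\|h_{i,a}\|^2$. The operator ${\rm Id}-\sigma^2\sum_i\sum_{a<q}h_{i,a}\otimes h_{i,a}$ on $V$ is nonnegative. So the standard Gaussian vector $x$ can be realized as
\[
x=x_0+x_1+\cdots+x_{q-1},\qquad x_a=\sigma\sum_{i=1}^N\zeta_{i,a}h_{i,a}\quad(1\leq a\leq q-1),
\]
where the $\zeta_{i,a}$ are standard Gaussian, $x_0$ is a centered Gaussian vector, and all of these and $\omega$ are independent.

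For $1\leq a\leq q-1$, let $x_a^0,x_a^1$ be independent copies of $x_a$, with coefficients $\zeta_{i,a}^0,\zeta_{i,a}^1$. Applying the Cauchy--Schwarz inequality once in each variable $x_a$ gives
\[
P(\mathcal E)^{2^{q-1}}\leq P\big(\mathcal E\mbox{ holds at }x_0+x_1^{\kappa_1}+\cdots+x_{q-1}^{\kappa_{q-1}}\mbox{ for all }\kappa\in\{0,1\}^{q-1}\big).
\]
On the last event, the alternating sum of $Y_i$ over these $2^{q-1}$ points is at most $2^{q-1}C_0\e$ in absolute value. This sum is a finite difference of order $q-1$, so it only involves the top degree part of $Y_i$. It equals
\[
q!\,f(x_1^1-x_1^0,\ldots,x_{q-1}^1-x_{q-1}^0,h_{i,q})=q!\,\sigma^{q-1}t_i\prod_{a=1}^{q-1}(\zeta_{i,a}^1-\zeta_{i,a}^0),
\]
because the system is diagonal. The products on the right are independent as $i$ varies. Each of them is at most $y$ in absolute value with probability at most $Cy^{1/(q-1)}$. This is a case of the Carbery--Wright inequality, and it also follows by noting that one factor must be at most $y^{1/(q-1)}$. Therefore $P(\mathcal E)^{2^{q-1}}\leq C(\e/\tau)^{N/(q-1)}$, which implies the claim.\fin

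\begin{prop}\label{negative}
Let $\ff$ consist of $m$ kernels of orders at most $d$, and let $p>0$. Assume that $(B_N)$ holds for some $N\geq d2^d(3d+3)(m+p)$. Then $E[\lambda_G^{-p}]<\infty$ for every $G$ with leading kernels $\ff$.
\end{prop}

\proof Constants may depend on $G$, $p$ and the diagonal systems, but not on $y$ or $\theta$ below. Put $\gamma=N/(d2^d)$ and let $0<y<d^{-1/2}$. We first show that, for every unit vector $\theta\in\R^m$,
\begin{equation}\label{onedir}
P\Big(\Big\|\sum_l\theta_lDG_l\Big\|\leq2y^{3d+2},\ \Lambda_G\leq1/y\Big)\leq Cy^{2\gamma}.
\end{equation}

Write $\theta^{(q)}=(\theta_l)_{l:\,q_l=q}$. Let $q$ be the largest index with $|\theta^{(q)}|\geq y^{3q}$; it exists because some $|\theta^{(q)}|$ is at least $d^{-1/2}$. Set $F=\sum_{l:\,q_l\leq q}\theta_lG_l$. The omitted coordinates of $\theta$ have Euclidean norm at most $\sqrt d\,y^{3q+3}$. Hence, on the event in (\ref{onedir}),
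\[
\|DF\|\leq2y^{3d+2}+\sqrt d\,y^{3q+2}\leq(2+\sqrt d)\,y^{3q+2}.
\]
The leading kernel of $F\in\PP_q$ is $\sum_{l:\,q_l=q}\theta_lf_l$. Each of the $N$ bases given by $(B_N)$ contains a weight $t_i$ with $|\theta^{(q)}\cdot t_i|\geq c|\theta^{(q)}|\geq cy^{3q}$. Apply Lemma \ref{smallball} to these $N$ blocks, with $\tau=cy^{3q}$. There are finitely many possible choices of blocks, so we obtain (\ref{onedir}).

Next, take a $y^{3d+3}$-net of the unit sphere with at most $Cy^{-(3d+3)m}$ points. If $\lambda_G\leq y^{3d+2}$ and $\Lambda_G\leq1/y$, the event in (\ref{onedir}) occurs for some $\theta$ in the net. Since $\Lambda_G$ has moments of all orders,
\[
P(\lambda_G\leq y^{3d+2})\leq P(\Lambda_G>1/y)+Cy^{2\gamma-(3d+3)m}\leq Cy^{(3d+3)p}.
\]
Thus $P(\lambda_G\leq\e)\leq C\e^{p'}$ for small $\e$, with $p'=p(3d+3)/(3d+2)>p$. The result follows.\fin

Together, Lemma \ref{blocks} and Proposition \ref{negative} provide an integer $\rho(d,m,p)$ such that, whenever $G$ has as leading kernels a family $\ff$ of $m$ kernels of orders at most $d$,
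\begin{equation}\label{quant}
\str(\ff)>\rho(d,m,p)\quad\Longrightarrow\quad E[\lambda_G^{-p}]<\infty.
\end{equation}

\subsection{End of the proof}

The implication $(a)\Rightarrow(b)$ follows from (\ref{quant}). The assertion on the density then follows from Lemma \ref{local} with $\psi=1$.

Assume now that $(a)$ fails. There are an order $q$ and a unit vector $\theta$, supported on $\{l:q_l=q\}$, such that
\[
f:=\sum_l\theta_lf_l=\sum_{i=1}^na_i\sot b_i.
\]
If $n=0$, the vector $(I_{q_l}(f_l))_l$ has a vanishing Malliavin determinant, and $(b)$ fails. Let $n\geq1$. Denote by $A_i,B_i$ the multiple integrals of $a_i,b_i$, and set $U=(A_1,B_1,\ldots,A_n,B_n)$. Choose $R$ with $P(\Lambda_U\leq R)>0$, and let $\nu=P(U\in\cdot\,,\Lambda_U\leq R)$.

Start from a closed unit cube of $\R^{2n}$ with positive $\nu$-mass, and repeatedly select a half-size subcube of largest mass. The cubes shrink to a point $z=(\alpha_1,\beta_1,\ldots,\alpha_n,\beta_n)$ satisfying $\nu(\{x:|x-z|\leq\e\})\geq c\e^{2n}$ for $\e\leq1$. Set
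\[
Y=\sum_{i=1}^n(A_i-\alpha_i)(B_i-\beta_i).
\]
Then $\|DY\|\leq|U-z|\Lambda_U$, so that $P(\|DY\|\leq R\e)\geq c\e^{2n}$ and $E[\|DY\|^{-2n}]=\infty$.

By (\ref{product}), $Y-I_q(f)\in\PP_{q-1}$. Adding a suitable multiple of this difference to one component of $(I_{q_l}(f_l))_l$, we obtain a vector $G$ with leading kernels $\ff$ and with $\sum_l\theta_lG_l=Y$. Since $\lambda_G\leq\|DY\|$, assertion $(b)$ fails.\fin

Note that we have proved $(a)\Rightarrow[(B_N)\mbox{ for all }N]\Rightarrow(b)\Rightarrow(a)$. The middle property is therefore a third equivalent condition.

\section{Proofs of Theorems \ref{main} and \ref{structure} and of the corollaries}

\subsection{Proof of Theorem \ref{structure}}

By Theorem \ref{criterion}, Theorem \ref{structure} follows from part (i) of the next lemma. Part (ii) will be used for Theorem \ref{main}(ii).

\begin{lemma}\label{regular}
Let $F_1,\ldots,F_r\in\PP_d$ be not all constant. One can write $F_i=Q_i(G)$, with $\deg Q_i\leq d$ and $G=(I_{q_l}(f_l))_{l\leq m}$, $1\leq q_l\leq d$, so as to meet either one of the following requirements:
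\begin{enumerate}
\item[(i)] $\str(\ff)=\infty$;
\item[(ii)] $\str(\ff)>\rho(m)$ and $m\leq M$, where $\rho:\N\to\N$ is any function given in advance and $M$ depends only on $d$, $r$ and $\rho$.
\end{enumerate}
\end{lemma}

\proof Give weight $q$ to a variable standing for an integral of order $q$. Start with the chaotic components of positive order of the $F_i$. There are at most $rd$ of them, and each $F_i$ is a polynomial in them of weighted degree at most $d$.

Suppose that the current family has $m$ members and does not have the required strength. Then, for some $l$ and with $q=q_l$,
\[
f_l=\sum_{k\neq l,\ q_k=q}\theta_kf_k+\sum_{i=1}^na_i\sot b_i,
\]
where $n<\infty$ in case (i) and $n\leq\rho(m)$ in case (ii). By (\ref{product}), $I_q(f_l)$ is a polynomial of weighted degree at most $q$ in the other members of order $q$ and in at most $2n+d$ new integrals of orders less than $q$. The new integrals are those of the $a_i$ and $b_i$, and the chaotic components of the remainder. Remove $f_l$ and add the new kernels. Each $F_i$ is still a polynomial of weighted degree at most $d$ in the family.

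At each step, the vector $(m_d,\ldots,m_1)\in\N^d$ counting the kernels of each order decreases in the lexicographic order. The procedure therefore stops. In case (ii), the total $m$ increases by at most $2\rho(m)+d$ at each step. The finite sequences in $\N^d$ that obey these two rules, and start with a total of at most $rd$, form a finitely branching tree without infinite branch. By K\"onig's lemma this tree is finite, which gives the bound $M$.\fin

\subsection{Proof of Corollary \ref{vector}}

The following lemma is what replaces Sard's theorem on the Wiener space.

\begin{lemma}\label{jacobian}
Let $Q:\R^m\to\R^r$ be polynomial, let $G\in\PP^m$ satisfy $\lambda_G>0$ almost surely, and let $F=Q(G)$. There exist real polynomials $h\neq0$ on $\R^r$ and $A\geq0$ on $\R^m$ such that
\begin{equation}\label{hbound}
h(F)^2\leq A(G)\,\lambda_G^{-2r}\det\Gamma_F .
\end{equation}
If $r=1$ and $\deg Q\leq d$, one can take $h$ with at most $d^m$ distinct zeros.
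\end{lemma}

\proof Let $J$ be the Jacobian matrix of $Q$, and let $M_1,\ldots,M_n$ be its $r\times r$ minors (there are none if $m<r$). By (A1), there is a polynomial $h_0\neq0$ such that $h_0\circ Q$ vanishes at the common complex zeros of the $M_j$. Multiplying $h_0$ by the polynomial with conjugate coefficients, we may assume that it is real. By (A2), a power $h$ of $h_0$ satisfies
\[
h\circ Q=\sum_jA_jM_j,
\]
and the polynomials $A_j$ may be taken real. By the chain rule, $\Gamma_F=J\Gamma_GJ^T\geq\lambda_G^2JJ^T$, with $J$ evaluated at $G$. The Cauchy--Binet formula gives
\[
\det\Gamma_F\geq\lambda_G^{2r}\sum_jM_j(G)^2.
\]
Then (\ref{hbound}) follows from the Cauchy--Schwarz inequality, with $A=\sum_jA_j^2$.

If $r=1$, then $Q$ is constant on each irreducible component of its complex critical set. By (A3), it has at most $d^m$ complex critical values. They form a set stable under conjugation, and we take for $h_0$ the monic polynomial with these roots.\fin

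We now prove Corollary \ref{vector}. The case of constant $F$ is trivial. Otherwise write $F=Q(G)$ as in Theorem \ref{structure}. Lemma \ref{jacobian} gives (\ref{sard}) with $Z=A(G)\lambda_G^{-2r}$, which has moments of all orders.

If $\psi\in C_b^\infty$ and $|h|$ is bounded below by a positive constant on the support of $\psi$, then (\ref{sard}) implies (\ref{locneg}) for all $K$. By Lemma \ref{local}, with $\mu$ the law of $F$,
\begin{equation}\label{schwartz}
\psi\mu\mbox{ has a density in }\mathcal S(\R^r).
\end{equation}
Hence $\mu$ has a $C^\infty$ density on $\{h\neq0\}$. Finally, $G$ has a density. So either the polynomial $h\circ Q$ is zero, and then $h(F)=0$ almost surely, or it is not, and then $\mu$ gives no mass to $\{h=0\}$.\fin

\subsection{Proof of Theorem \ref{main}}

(i) Apply the preceding argument with $r=1$, and let $\Sigma$ be the finite set of real zeros of $h$. The law of $F$ has no atoms, by Shigekawa's theorem. If $\psi\in C_b^\infty(\R)$ vanishes in a neighborhood of $\Sigma$, then $|h|$ is bounded below on its support, and $\psi p_F\in\mathcal S(\R)$ by (\ref{schwartz}). This gives both the smoothness off $\Sigma$ and the decay at infinity.

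\medskip\noindent
(ii) Put $K=k+2$ and $p=2K+1$. Apply Lemma \ref{regular}(ii) with $\rho(m)=\rho(d,m,4p)$. We get $F=Q(G)$, where $\deg Q\leq d$ and $G$ has $m\leq M(d,k)$ components. By (\ref{quant}), $E[\lambda_G^{-4p}]<\infty$.

Take $h$ and $A$ from Lemma \ref{jacobian}. By the Cauchy--Schwarz inequality, $A(G)\lambda_G^{-2}$ has a finite moment of order $p$. So (\ref{hbound}) implies (\ref{locneg}) for every smooth $\psi$ with compact support in $\{h\neq0\}$. By Lemma \ref{local}, $p_F$ is $C^k$ outside the zeros of $h$. We may thus take $n(d,k)=d^{M(d,k)}$.\fin

\subsection{Proof of Corollary \ref{zeta}}

We may assume that $Y$ is not constant. Write $Y=Q(G)$ as in Theorem \ref{structure}, let $g\in\mathcal S(\R^m)$ be the density of $G$, and set $P=Q^2$. From here on, the argument is Bernstein's \cite{Ber}. For ${\rm Re}\,s$ large, (A4) and integration by parts give
\[
E[|Y|^{2s}]=\int P^sg\,dx=\frac1{b(s)b(s+1)\cdots b(s+n-1)}\int P^{s+n}g_n(s,\cdot)\,dx.
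\]
Here $g_n$ is a polynomial in $s$ with coefficients in $\mathcal S(\R^m)$, obtained by applying to $g$ the transposes of $\mathcal D(s),\ldots,\mathcal D(s+n-1)$. The last integral is holomorphic for ${\rm Re}\,s>-n$. Since $n$ is arbitrary, we obtain the meromorphic extension, and its poles are negative rational numbers.

Note that $Y\neq0$ almost surely, and that $z\mapsto E[|Y|^z\mathbf 1_{\{|Y|\geq1\}}]$ is entire. The rest of $E[|Y|^z]$ is the Laplace transform of a positive measure on $(0,\infty)$, with abscissa of convergence $-p^*$. By Landau's theorem \cite[Chapter II, Theorem 5b]{Wid}, such a transform is singular at its abscissa of convergence when the latter is finite. In that case $-p^*$ is a pole. Hence $p^*$ is a positive rational number, and $E[|Y|^{-p}]\to\infty$ as $p\uparrow p^*$. Since $|Y|^{-p}\leq1+|Y|^{-p^*}$ for $0\leq p\leq p^*$, we conclude that $E[|Y|^{-p^*}]=\infty$.\fin

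\section{Proof of Theorem \ref{herm}}

Set $t_0=0$ and $g_j=f_{t_j}-f_{t_{j-1}}$. Non-degeneracy is preserved by invertible linear maps, so it suffices to treat the vector of increments $(I_q(g_j))_{j\leq m}$. By the remark ending Section 3, it is enough to check $(B_N)$ for $(g_1,\ldots,g_m)$ and every $N$.

Note that $\alpha\in(\frac12,1)$. For $\phi\in C_c^\infty((0,\infty))$, define
\[
h_\phi(y)=\frac1{\Gamma(\alpha)\Gamma(1-\alpha)}\int_{-\infty}^y(y-z)^{\alpha-1}\phi'(z)\,dz.
\]
This function is bounded and vanishes on $(-\infty,0]$. An integration by parts shows that it is $O(y^{\alpha-2})$ as $y\to\infty$, so $h_\phi\in L^2(\R)$. By the beta integral,
\[
\int_\R(s-y)_+^{-\alpha}h_\phi(y)\,dy=\int_{-\infty}^s\phi'(z)\,dz=\phi(s).
\]
It then follows from (\ref{hermite}) and Fubini's theorem that
\begin{equation}\label{localform}
g_j(h_{\phi_1},\ldots,h_{\phi_q})=c_{H,q}\int_{t_{j-1}}^{t_j}\phi_1(s)\cdots\phi_q(s)\,ds.
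\end{equation}

Choose $Nm$ nonzero, nonnegative, smooth functions $\phi_i$ with disjoint compact supports, $N$ of them in each interval $(t_{j-1},t_j)$. Put $h_{i,a}=h_{\phi_i}$ for all $a$. By (\ref{localform}), this is a diagonal system for $(g_1,\ldots,g_m)$. If $\phi_i$ is supported in the $j$th interval, the weight of the $i$th block is a positive multiple of the $j$th coordinate vector of $\R^m$. The weights therefore split into $N$ bases, and $(B_N)$ holds.\fin

\end{document}
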